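\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\vcal}{\mathcal{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ad}{\operatorname{Ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{mainprop}{{\sc Proposition}}
\newtheorem{maincor}[maintheo]{{\sc Corollary}}
\newtheorem{lem}{{\sc Lemma}}[section]

\title[Uniform $L^1$ and $L^p$ bounds]{Uniform $L^1$ and $L^p$ bounds for eigenfunctions on arithmetic hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

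\begin{abstract}
Let $\phi_\lambda$ be an $L^2$-normalized Hecke--Maass form on a compact congruence hyperbolic $3$-manifold. We prove, unconditionally, that $\|\phi_\lambda\|_{L^p}\le C$ for some $p>2$, with $C$ independent of the eigenvalue. Hence $\|\phi_\lambda\|_{L^1}\ge c>0$, which answers a question of Sogge and Zelditch for these eigenfunctions. The published bounds known to us all lose a power of $\lambda$.
\end{abstract}

\maketitle

Let $M$ be a compact oriented hyperbolic $3$-manifold, with volume $dV$ scaled to have mass one, and let $\phi_\lambda$ be a real function with
$$\Delta\phi_\lambda=-\lambda^2\phi_\lambda,\qquad \|\phi_\lambda\|_2=1 .$$
When $M$ is a congruence arithmetic manifold, $L^2(M)$ has an orthonormal basis of such functions which are also eigenfunctions of the Hecke operators (see \S\ref{HECKE}). They are called Hecke--Maass forms. Our main result is

\begin{maintheo}\label{MAIN}
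For every compact congruence hyperbolic $3$-manifold $M$ there are $p>2$ and $c,C>0$ such that every Hecke--Maass form on $M$ satisfies
$$\|\phi_\lambda\|_{p}\le C,\qquad \|\phi_\lambda\|_{1}\ge c .$$
\end{maintheo}

We recall where the problem comes from. On any compact $n$-manifold, Sogge and Zelditch \cite{SZ} proved the identity
\begin{equation}\label{DONG}
\int_M\big((\Delta+\lambda^2)f\big)\,|\phi_\lambda|\,dV=2\int_{\{\phi_\lambda=0\}}f\,|\nabla\phi_\lambda|\,dS
\end{equation}
and the bound $\|\phi_\lambda\|_1\ge c\lambda^{-(n-1)/4}$, and they deduced a polynomial lower bound for the nodal volume. The sharp lower bound conjectured by Yau is now a theorem of Logunov \cite{Lo}; for the present state of the upper bound see \cite{XYZ}. Sogge and Zelditch also asked whether $\|\phi_\lambda\|_1\ge c$ on negatively curved manifolds. This would say that a fixed part of the mass of $\phi_\lambda$ avoids high and narrow peaks. It is not a formal consequence of quantum unique ergodicity, which only tests $\phi_\lambda^2$ against fixed continuous functions.

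In negative curvature the bound of \cite{SZ} has been improved by powers of $\log\lambda$; see Hezari--Rivi\`ere \cite{HR} and Huang--Sogge \cite{HuS}. For Hecke--Maass forms, Marshall \cite{Ma} (on surfaces) and Hou \cite{Ho} (on $3$-manifolds) saved a small power of $\lambda$ in Sogge's $L^p$ bounds. On the modular surface, Ki \cite{Ki} obtained $\|\phi_\lambda\|_4\le C_\epsilon\lambda^\epsilon$. Bounded fourth moments on modular surfaces were obtained under the Lindel\"of hypothesis in \cite{BK}, and for dihedral forms in \cite{HK}. Theorem \ref{MAIN} has no loss, no unproved hypothesis and no exceptional subsequence. We do not settle the question of \cite{SZ} for general negatively curved manifolds; see \S\ref{IMPROVE}.

The proof takes place on the frame bundle $X$ of $M$, on which $G=\mathrm{PSL}_2(\C)$ acts on the right. Put
$$n_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad \bar n_w=\begin{pmatrix}1&0\\w&1\end{pmatrix},\qquad a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},$$
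$$B_r=\{n_z\bar n_wa_t:\ z,w,t\in\C,\ |z|,|w|\le r,\ |t|\le1\},\qquad 0<r\le 1 .$$
The set $xB_r$ is a tube of radius $r$ about a geodesic segment. Let $P_rf(x)$ be the mean of $f(xg)$ over $g\in B_r$. We write $q'$ for the exponent dual to $q$.

The first ingredient says that Hecke eigenfunctions have almost full dimension in phase space, at every scale and uniformly in the frequency.

\begin{mainprop}\label{ARITH}
Let $M$ be as in Theorem \ref{MAIN} and let $\epsilon>0$. There are $q\in(1,\frac32]$ and $C$ such that every Hecke eigenfunction $\psi\in L^2(X)$ of norm one satisfies
$$\big\|P_r|\psi|^2\big\|_{q}\le C\,r^{-\epsilon/q'},\qquad 0<r\le1 .$$
\end{mainprop}

The second is an inequality of Kakeya--Nikodym type (compare \cite{BS}) which contains no power of $\lambda$. It uses no arithmetic.

\begin{mainprop}\label{ANAL}
Let $M$ be any compact oriented hyperbolic $3$-manifold and let $1<q\le\frac32$. Every eigenfunction satisfies
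$$\|\phi_\lambda\|_{2q}^2\le C_{M,q}\,\ecal,\qquad \ecal=\sup_{\psi}\ \sup_{0<r\le1}\ r^{1/(10q')}\big\|P_r|\psi|^2\big\|_q,$$
where $\psi$ runs over the unit vectors in the closed span of the $G$-translates of $\phi_\lambda$.
\end{mainprop}

If $\phi_\lambda$ is a Hecke--Maass form, all these $\psi$ are Hecke eigenfunctions. So the two propositions give the $L^p$ bound of Theorem \ref{MAIN} with $p=2q$, and H\"older's inequality gives the $L^1$ bound. Together with \eqref{DONG} this yields

\begin{maincor}\label{NODAL}
The Hecke--Maass forms of Theorem \ref{MAIN} satisfy
$$c\lambda^2\le\int_{\{\phi_\lambda=0\}}|\nabla\phi_\lambda|\,dS\le C\lambda^2 .$$
Suppose that $\lambda\to\infty$ along a sequence for which $\phi_\lambda^2\,dV\to dV$ weakly. Then $\int_E\phi_\lambda^2\,dV\to V(E)$ for every measurable set $E$, and every weak limit of the measures $\lambda^{-2}|\nabla\phi_\lambda|\,dS$ on the nodal sets is equivalent to $dV$.
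\end{maincor}

For connected $M$ the weak convergence holds along the full sequence, by the theorem of Shem-Tov and Silberman \cite{STS}.

\subsection*{Nonzero levels}
Theorem \ref{MAIN} also gives a lower bound of Yau's order on a whole interval of levels.

\begin{maincor}\label{LEVEL}
There is $c>0$ such that the Hecke--Maass forms of Theorem \ref{MAIN} satisfy $\hcal^2(\{\phi_\lambda=t\})\ge c\lambda$ for all $|t|\le c$.
\end{maincor}

We close the introduction with the ideas of the proof and their sources. In Proposition \ref{ARITH} the phase of $\psi$ is discarded. The function $(P_r|\psi|^2)^{1/2}$ satisfies an inequality for each Hecke operator, as in the entropy argument of Bourgain and Lindenstrauss \cite{BL}, and it has frequency about $1/r$ at most, whatever the frequency of $\psi$. We apply a positive version of the amplifier of Iwaniec and Sarnak \cite{IS}. By a zero density theorem only a few automorphic representations survive. On each of these, the $L^4$ argument of Fefferman and C\'ordoba \cite{Co} moves any concentration to a coarser scale, and this sets up an induction.

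In Proposition \ref{ANAL} we use the broad--narrow decomposition of Bourgain and Guth \cite{BG}, Tao's bilinear theorem \cite{T}, and a splitting into high and low frequencies in the spirit of \cite{GMW}. The point is that in dimension three the gain from velocity averaging \cite{GLPS} exceeds the loss in the bilinear estimate, so the constants do not accumulate. Treating $L^p$ norms as invariant norms on a representation is an idea of Bernstein and Reznikov \cite{BR}.

Implied constants may depend on $M$ and on fixed exponents, but never on an eigenfunction or a scale.

\section{Proof of Proposition \ref{ARITH}}

\subsection{Tubes}
Write $R(g)f(x)=f(xg)$ and $K=\mathrm{PSU}(2)$, so that $M=X/K$. Matrix multiplication gives $a_tn_za_{-t}=n_{e^tz}$, $a_t\bar n_wa_{-t}=\bar n_{e^{-t}w}$ and
\begin{equation}\label{COMM}
\bar n_wn_z=n_{z/(1+wz)}\,\bar n_{w(1+wz)}\,a_{-2\log(1+wz)} .
\end{equation}
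Hence, in the coordinates $n_z\bar n_wa_t$, left multiplication by the three subgroups is generated by the holomorphic vector fields
\begin{equation}\label{FIELDS}
\partial_z,\qquad -z^2\partial_z+(1+2zw)\partial_w-2z\partial_t,\qquad z\partial_z-w\partial_w+\partial_t .
\end{equation}
They are divergence free, so Lebesgue measure in $(z,w,t)$ is Haar measure. The holomorphic Casimir operator computed from them is
\begin{equation}\label{CAS}
\Omega=\partial_z\partial_w+Z^2-Z,\qquad Z=\partial_t-w\partial_w .
\end{equation}

We write $P_r^*$ for the mean over a box $|z|,|w|\le Cr$, $|t|\le C$, with any fixed $C$. By \eqref{COMM}, for small $r$ the products and inverses of such boxes lie in boxes of the same kind. By a packing argument each is covered by $O(1)$ sets $gB_r$. Thus on nonnegative functions $P_r^*$ is dominated by a bounded sum of operators $R(g)P_r$, and our bounds for $P_r$ pass to $P_r^*$. Since $B_r$ has volume $\approx r^4$,
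\begin{equation}\label{TRIV}
P_r|\psi|^2\lesssim r^{-4},\qquad \big\|(P_r|\psi|^2)^{1/2}\big\|_4\lesssim r^{-1}\qquad\text{if }\|\psi\|_2=1 .
\end{equation}

Fix $0\le\beta\in C_c^\infty(\C)$ of integral one, positive on the closed unit disc. A smooth version of $P_r$ is $\tilde P_r=N_r\bar N_rD$, where
$$N_r=\int\beta(z)R(n_{rz})\,dz,\quad \bar N_r=\int\beta(w)R(\bar n_{rw})\,dw,\quad D=\int\beta(t)R(a_t)\,dt .$$

\subsection{Hecke operators}\label{HECKE}
Let $F$ be a number field with exactly one complex place. Let $\mathbf G$ be the projective group of a quaternion division algebra over $F$ ramified at all real places. Let $K'$ be the product of the compact groups $\mathbf G(F_v)$, $v$ real, with an open compact subgroup of $\mathbf G(\mathbb A_{\rm fin})$. Then
$$X=\mathbf G(F)\backslash\mathbf G(\mathbb A)/K'$$
is a finite union of compact quotients $\Gamma\backslash G$. When the groups $\Gamma$ are torsion free, $M=X/K$ is what we call a compact congruence hyperbolic $3$-manifold.

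All ideals $\fn$ below are prime to a fixed finite set $\Sigma$, which contains the primes where the algebra is ramified or $K'$ is not maximal hyperspecial. The Hecke operator $T_\fn$ is $(N\fn)^{-1/2}$ times a sum over $\sum_{\mathfrak d|\fn}N\mathfrak d$ translates at the finite places. It is self-adjoint, preserves positivity and commutes with $G$, and $T_\fp^2=T_{\fp^2}+1$. A Hecke eigenfunction is a joint eigenfunction of all the $T_\fn$.

We have $L^2(X)=\bigoplus\vcal_\pi$, where $\vcal_\pi$ is the space of $K'$-fixed vectors of the automorphic representation $\pi$. On $\vcal_\pi$ the operators $T_\fn$ and $\Omega$ act by scalars $t_\pi(\fn)$ and $\mu_\pi$. Finitely many of the $\pi$ that occur are one-dimensional, and these give locally constant functions.

Fix $0\le\omega\in C_c^\infty(0,\infty)$ with $\omega\ge1$ on $[1,2]$. For $0<\vartheta<\frac1{10}$ put $Y=r^{-\vartheta}$ and
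$$\tcal=\frac1Y\sum_\fn\omega\Big(\frac{N\fn}Y\Big)(T_\fn+T_{\fn^2}).$$
Trivially $\|\tcal\|\lesssim Y^2$. Let $\tcal_\pi$ be the eigenvalue of $\tcal$ on $\vcal_\pi$.

\begin{lem}\label{EXC}
Among the infinite-dimensional $\pi$ with $|\mu_\pi|\le r^{-3}$, all but $O(r^{-C_0\vartheta})$ satisfy $|\tcal_\pi|\lesssim r^{\vartheta^2/3}$. Here $C_0$ depends only on $F$.
\end{lem}

\begin{proof}
We use the zero density theorem of Thorner and Zaman \cite{TZ}. Consider the cuspidal representations of $\mathrm{GL}_n$ over $F$ with central character of finite order and analytic conductor at most $Q$. For $\frac12\le\sigma\le1$, the total number of zeros of their $L$-functions in $\Re s>\sigma$, $|\Im s|\le Q$ is $O_\epsilon(Q^{c(1-\sigma)+\epsilon})$, where $c=c(n,F)$.

By the Jacquet--Langlands correspondence \cite{JL} we may regard $\pi$ as a cuspidal representation of $\mathrm{PGL}_2$. By Gelbart and Jacquet \cite{GJ}, $\Ad\pi$ is an isobaric sum of cuspidal representations. Its constituents of degree one are nontrivial quadratic characters unramified outside $\Sigma$, so they come from a finite set. Away from the complex place the conductor of $\pi$ is bounded in terms of $K'$. At that place $1+|\mu_\pi|$ is comparable to one plus the squared size of the Langlands parameter. So $\pi$ and the constituents of $\Ad\pi$ have analytic conductor at most $Q=Cr^{-6}$.

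Call $\pi$ exceptional if $\pi$, or a constituent of $\Ad\pi$ of degree at least two, has an $L$-function with a zero in $\Re s>1-\vartheta$, $|\Im s|\le Q$. Such a constituent determines $\Ad\pi$. By \cite[Theorem 4.1.2]{Ra} it then determines $\pi$ up to a twist, which must be quadratic and unramified outside $\Sigma$. Hence there are $O(r^{-C_0\vartheta})$ exceptional $\pi$.

For the other $\pi$, these $L$-functions are $O_\epsilon(Q^\epsilon)$ in $\Re s\ge1-\vartheta/2$, $|\Im s|\le Q/2$. This is Littlewood's argument: the Borel--Carath\'eodory theorem bounds $\log L$ by $O(\log Q)$ in a slightly larger region, and the three circles theorem lowers the exponent of $\log Q$ below one. Now
$$\sum_\fn\frac{t_\pi(\fn)+t_\pi(\fn^2)}{(N\fn)^{s}}=L^\Sigma(s,\pi)+\frac{L^\Sigma(s,\Ad\pi)}{\zeta_F^\Sigma(2s)}$$
is holomorphic in $\Re s>\frac12$. Apply Mellin inversion on the line $\Re s=1-\vartheta/2$. The range $|\Im s|>Q/2$ is negligible, by the convexity bound and the rapid decay of the Mellin transform of $\omega$. We get $|\tcal_\pi|\lesssim_\epsilon Y^{-\vartheta/2}Q^\epsilon$, which suffices.
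\end{proof}

\subsection{A square function estimate}
On $\C^2$ we use the characters $e^{i\Re(\sigma_1\zeta_1+\sigma_2\zeta_2)}$, and $T_m$ denotes the Fourier multiplier operator with symbol $m$. Tile $\C^2$ by cubes of side $L$. Let $v^\sharp$ be the function equal on each cube to the quadratic mean of $v$ over that cube.

\begin{lem}\label{CORD}
Let $L$ be large, $1\le A\le L^{1/10}$ and $\frac12A^{-2}\le|\mu|\le2A^2$. There is a function $0\le m\le1$, equal to one on
$$\{A^{-1}\le|\sigma_1|\le A,\ \ |\sigma_2-\mu/\sigma_1|\le L^{-2}\},$$
such that $\|T_mv\|_4\lesssim A^C(\log L)\|v^\sharp\|_4$ for all $v$, with $C$ absolute.
\end{lem}

\begin{proof}
We suppress powers of $A$. Put $h(s)=\mu/s$. Take a smooth partition of unity $\chi_j$ on the annulus, at scale $1/L$ and with centers $s_j$, and a cutoff $\chi$ equal to one on the unit disc. Let $m=\sum m_j$, where
$$m_j=\chi_j(\sigma_1)\,\chi\big(L^2(\sigma_2-h(\sigma_1))\big).$$
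After splitting the sum into $O(A^C)$ parts, we may assume that all $\chi_j$ are supported in a disc on which $h''$ varies by at most one percent. If $u_1+u_2=u_3+u_4$ in that disc, then
$$|h(u_1)+h(u_2)-h(u_3)-h(u_4)|\approx|u_1-u_3||u_1-u_4| .$$
So the sets $\operatorname{supp}m_j+\operatorname{supp}m_l$ have bounded overlap, and Plancherel's theorem gives $\|T_mv\|_4^4\lesssim\int(\sum_j|T_{m_j}v|^2)^2$.

The kernel of $T_{m_j}$ is bounded, for any fixed large $N$, by a multiple of
$$k_j(\zeta)=L^{-6}\big(1+L^{-1}|\zeta_1+h'(s_j)\zeta_2|+L^{-2}|\zeta_2|\big)^{-N}.$$
Let $v_j$ be a smooth Fourier cutoff of $v$ to a ball of radius $O(1/L)$, the cutoff being one on $\operatorname{supp}m_j$, and put $g_j=|v_j|^2$. Then $|T_{m_j}v|^2\lesssim k_j*g_j$. Bessel's inequality bounds $\sum g_j$ by a rapidly decreasing average of $|v|^2$ at scale $L$, so $\|\sum g_j\|_2\lesssim\|v^\sharp\|_4^2$.

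It remains to bound $\sum_{j,l}\langle k_j*k_l*g_j,g_l\rangle$. Fix a dyadic $d$ and consider the pairs with $|s_j-s_l|+1/L\approx d$. Each lies in a member $I$ of a boundedly overlapping family of discs of radius $O(d)$. The two tubes meet in volume $O(L^4d^{-2})$. Therefore $k_j*k_l\lesssim w_I$, where $w_I$ has integral one and is adapted to the tube with radii $dL^2$ and $L^2$ in the direction given by $I$. These pairs contribute at most a constant times
$$\sum_I\Big\|\sum_{s_j\in I}g_j\Big\|_2^2\lesssim\Big\|\sum_jg_j\Big\|_2^2 .$$
There are $O(\log L)$ values of $d$.
\end{proof}

\subsection{A single representation}
Write $f\in\ocal(a,b)$ if $|f|\le f_1+f_2$ with $f_i\ge0$, $\|f_1\|_4\lesssim a$ and $\|f_2\|_2\lesssim b$. This is equivalent to
$$\int\min(|f|^4a^{-4},\,|f|^2b^{-2})\lesssim1 .$$
So it depends only on the distribution of $|f|$, and one may take for $f_1,f_2$ the parts of $|f|$ on the sets where it is below and above $a^2/b$. For $0<\alpha\le1$ consider the statement

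\medskip
\noindent$(H_\alpha)$\quad\emph{There is $\eta>0$ such that $(P_r|\psi|^2)^{1/2}\in\ocal(r^{-\alpha},r^\eta)$, uniformly in $r$ and in the Hecke eigenfunction $\psi$ of norm one.}
\medskip

\noindent By \eqref{TRIV}, $(H_1)$ holds. In proving $(H_\alpha)$ we may take $r$ small and dyadic.

\begin{lem}\label{ONE}
Assume $(H_\alpha)$. Then there is $\eta'>0$ such that $\tilde P_r\psi\in\ocal(r^{-0.91\alpha},r^{\eta'})$, uniformly in $\pi$ and in the unit vector $\psi\in\vcal_\pi$.
\end{lem}

\begin{proof}
By density we may take $\psi$ smooth. Write $N_r=\sum_sE_s$ over dyadic $s\in[r,1]$, where $E_1=N_1$ and $E_s=N_s-N_{2s}$ for $s<1$. Define $\bar E_s$ in the same way. Conjugation by a suitable real $a_u$ turns $E_s\bar E_{s'}D$ into
$$E\psi(x)=\iint k(\zeta)\beta(t)\,\psi(xn_{\rho\zeta_1}\bar n_{\rho\zeta_2}a_t)\,d\zeta\,dt,\qquad\rho=\sqrt{ss'}\ge r,$$
where $k$ is one of four fixed test functions on $\C^2$. Since $R(a_u)$ preserves $\vcal_\pi$ and distributions, it suffices to show that $E\psi\in\ocal(r^{-0.905\alpha},r^{c})$ for some $c>0$. The sum of $O(\log^2r)$ such terms is then acceptable.

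We always have $|E\psi|\lesssim(P_\rho^*|\psi|^2)^{1/2}$. This is enough for $\rho\ge r^{\alpha/2}$ by \eqref{TRIV}, and for $r^{1/2}\le\rho\le r^{\alpha/2}$ by $(H_\alpha)$. So let $\rho<r^{1/2}$. Then $s,s'<1$, and $\hat k$ vanishes on both coordinate axes. Put $L=\rho^{-1/10}$ and $A=L^\epsilon$, with $\epsilon$ small. Let $\chi$ be a cutoff equal to one on the unit ball, and define
$$\Psi(x,\zeta)=\int\beta(t)\psi(xn_{\rho\zeta_1}\bar n_{\rho\zeta_2}a_t)\,dt,$$
$$u(x,\zeta)=\chi(L^{-3}\zeta)\int k(\zeta')\Psi(x,\zeta+\zeta')\,d\zeta' .$$
Norms on $X\times\C^2$ are taken with respect to $L^{-12}\,dx\,d\zeta$.

By \eqref{COMM}, for $|\zeta|\lesssim L^3$, left multiplication by $n_{\rho\zeta_1}\bar n_{\rho\zeta_2}$ acts on bounded values of the coordinates $(\zeta',t)$ as translation by $(\zeta,0)$, up to an error $O(\rho^2L^6)=O(L^{-14})$. It preserves the measure. Hence
\begin{equation}\label{LOCAL}
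E\psi(xn_{\rho\zeta_1}\bar n_{\rho\zeta_2})=u(x,\zeta)+O_{L^2}(L^{-14})\qquad\text{on }|\zeta|\le L^3 .
\end{equation}
For the same reason, $u^\sharp(x,\zeta)$ is bounded by a multiple of $(P^*_{L\rho}|\psi|^2)^{1/2}$ at the point $xn_{\rho\zeta_1}\bar n_{\rho\zeta_2}$. It vanishes unless $|\zeta|\lesssim L^3$. So $(H_\alpha)$ gives
\begin{equation}\label{SHARP}
u^\sharp\in\ocal\big((L\rho)^{-\alpha},(L\rho)^\eta\big).
\end{equation}

We next locate the Fourier transform of $u$ in $\zeta$. Insert \eqref{CAS} in the equation $\Omega\psi=\mu_\pi\psi$, multiply by $\rho^2$, and move the derivatives in $Z^2-Z$ onto $k$ and $\beta$. Those terms are $O_{L^2}(\rho^2L^6)$, and the terms in which $\chi$ is differentiated are $O_{L^2}(L^{-3})$. With $\mu=-4\rho^2\mu_\pi$ we obtain
$$\|(\sigma_1\sigma_2-\mu)\hat u\|_2\lesssim L^{-3}.$$
Also, moving $\chi$ inside the convolution changes $u$ by $O_{L^2}(L^{-3})$, and $|\hat k|\lesssim A^{-1}$ unless $A^{-1}\le|\sigma_1|,|\sigma_2|\le A$. If $|\mu|\notin[\frac12A^{-2},2A^2]$, these two facts give $\|u\|_2\lesssim A^{-1}$, and we are done by \eqref{LOCAL}. Otherwise they give
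$$u=T_mu+O_{L^2}(A^{-1}),$$
with $m$ as in Lemma \ref{CORD}.

By \eqref{SHARP}, sorting the cubes by the size of $u^\sharp$ gives $u=u_1+u_2$ with $\|u_1^\sharp\|_4\lesssim(L\rho)^{-\alpha}$ and $\|u_2\|_2\lesssim(L\rho)^\eta$. Apply Lemma \ref{CORD} to $u_1$ for each $x$, and Plancherel's theorem to $u_2$. By \eqref{LOCAL} and the invariance of the measure on $X$,
$$E\psi\in\ocal\big(A^C(\log L)(L\rho)^{-\alpha},\ (L\rho)^\eta+A^{-1}\big).$$
Here $r^{0.9}\le L\rho\le r^{0.45}$ and $r^{-1/20}\le L\le r^{-1/10}$. It remains to take $\epsilon$ small in terms of $\alpha$.
\end{proof}

\subsection{The induction}
We show that $(H_\alpha)$ implies $(H_{0.92\alpha})$. Let $\psi$ have norm one and Hecke eigenvalues $t(\fn)$. Put $f=(P_r|\psi|^2)^{1/2}$ and $f^*=(P_r^*|\psi|^2)^{1/2}$. If the box defining $P_r^*$ is large enough, then $f(x)\lesssim f^*(xg)$ for all $g$ in the support of $\tilde P_r$. Hence $f\lesssim\tilde P_rf^*$.

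The number $f^*(x)$ is a Hilbert space norm of $g\mapsto\psi(xg)$. So the triangle inequality gives $|t(\fn)|f^*\le T_\fn f^*$. Since $|t(\fp)|+|t(\fp^2)|\ge\frac12$, the prime ideal theorem gives $f^*\lesssim(\log Y)\tcal f^*$. Writing $f^*_\pi$ for the component of $f^*$ in $\vcal_\pi$, we get
$$f\lesssim(\log Y)\sum_\pi\tcal_\pi\tilde P_rf^*_\pi,\qquad\sum_\pi\|f^*_\pi\|_2^2=1 .$$
The terms of the first sum are mutually orthogonal. We divide them into four groups.

(a) The one-dimensional $\pi$ contribute $O(Y^2)$ in $L^\infty$.

(b) By \eqref{CAS}, $\|\tilde P_r\Omega\|\lesssim r^{-2}$. So the $\pi$ with $|\mu_\pi|>r^{-3}$ contribute $O(Y^2r)$ in $L^2$.

(c) The remaining $\pi$ which satisfy the bound of Lemma \ref{EXC} contribute $O(r^{\vartheta^2/3})$ in $L^2$.

(d) By Lemmas \ref{EXC} and \ref{ONE}, the sum of all other terms lies in
$$\ocal\big(r^{-0.91\alpha-(C_0+2)\vartheta},\ r^{\eta'-(C_0+2)\vartheta}\big).$$

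Choosing $\vartheta$ small in terms of $\alpha$ and $\eta'$ proves $(H_{0.92\alpha})$. Thus $(H_\alpha)$ holds for all $\alpha\in(0,1]$.

To finish, take $\alpha=\min(1,\epsilon/4)$ and write $f=f_1+f_2$ as in $(H_\alpha)$, with $f_i\ge0$. Since $\|f_1\|_2\le1$, H\"older's inequality gives $\|f_1\|_{2q}^2\lesssim r^{-4\alpha/q'}$. By \eqref{TRIV}, $\int f_2^{2q}\lesssim r^{2\eta-4(q-1)}$, which is bounded if $q\le1+\eta/2$. This proves Proposition \ref{ARITH}.\qed

\section{Proof of Proposition \ref{ANAL}}

Put $p=2q$, $\gamma=1/q'$ and $\kappa=\gamma/10$. Since $\ecal\ge1$, we may assume that $\lambda^2=1+\tau^2$ with $\tau$ large. Let $H$ and $H'$ generate $a_t$ for real and for imaginary $t$. Let $U_1,U_2$ and $U_3,U_4$ be fixed real bases of the Lie algebras of $\{n_z\}$ and $\{\bar n_w\}$. We write $|k|$ for the distance from $k\in K$ to the identity.

\subsection{Velocity averaging}

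\begin{lem}\label{VEL}
Let $0<\delta,\ell\le1$ and $0<s\le\ell\delta$. Let $S$ be the integral of $R(k)$ against a measure on $K$ of mass $O(1)$, and suppose that $\|SR(k)-S\|_{2\to2}\lesssim|k|/\delta$. Then for $U\in\{U_1,\dots,U_4\}$ and $h\in C^\infty(X)$,
$$\|S(sUh)\|_q\lesssim\Big(\frac s{\ell\delta}\Big)^{0.9\gamma}\sum_{i,j\in\{0,1\}}\|(sU)^i(\ell H)^jh\|_q .$$
\end{lem}

\begin{proof}
Conjugating by the Weyl element if necessary, we may assume that $U$ is $U_1$ or $U_2$. For $Y$ in the Lie algebra, put $I_Y=\int_0^1R(e^{uY})\,du$ and $J_Y=\int_0^1(u-1)R(e^{uY})\,du$. Then
$$1=I_Y+J_YY,\qquad Y=(R(e^Y)-1)+(1-I_Y)Y .$$
Apply the first identity, with $Y=\ell H$, to the function $sUh$. Use $[H,U]=U$, and then the second identity with $Y=sU$. It thus suffices to prove $\|T\|_{q\to q}\lesssim\varepsilon^{0.9\gamma}$, where $\varepsilon=s/(\ell\delta)$ and
$$T=S\iint R(a_tn_z)\,\alpha(t)\,dt\,dm(z).$$
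Here $\alpha$ is real and supported in $[0,\ell]$, its supremum and total variation are $O(1/\ell)$, and $m$ is a real measure on $\{|z|\lesssim s\}$ of norm $O(1)$ and integral zero.

Clearly $T$ is bounded on $L^1$. By interpolation it is enough to show that $\|TT^*\|_{2\to2}\lesssim\varepsilon\log(2/\varepsilon)$. Now
$$TT^*=\iiint\alpha(t_0)\,\Theta_{t_0}\big(e^{t_0}(z_1-z_2)\big)\,dm(z_1)\,dm(z_2)\,dt_0,$$
$$\Theta_{t_0}(z)=\int\alpha(t+t_0)\,SR(a_tn_z)S^*\,dt .$$
As $m$ has integral zero, we need only bound $\Theta_{t_0}(z)-\Theta_{t_0}(0)$ for $|z|\lesssim s$. The range $|t|\le Cs/\delta$ contributes $O(\varepsilon)$.

For larger $|t|$, the isometry $a_tn_z$ moves the base point of $\mathbb H^3$ a distance $\approx|t|$, to within $O(s)$ of the vertical axis. Hence $a_tn_z=k_1a_{t'}k_2$, where $t'$ has the sign of $t$ and
$$|k_1|,|k_2|\lesssim s/|t|,\qquad\cosh t'=\cosh t+\tfrac12e^t|z|^2 .$$
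Removing $k_1$ and $k_2$ costs $O(s/(\delta|t|))$, which integrates to $O(\varepsilon\log(2/\varepsilon))$. Finally $t'-t=O(s)$ and $dt'/dt=1+O(s^2/t^2)$. So the substitution $t\mapsto t'$ changes the measure $\alpha(t+t_0)\,dt$ on this range by $O(s/\ell)$ in norm.
\end{proof}

\subsection{Bumps and kernels}
The translates of $\phi_\lambda$ span a copy of the spherical principal series. We realize it on $L^2(S^2)$ by
$$\pi(g)\chi(b)=|(g^{-1})'(b)|^{1+i\tau}\chi(g^{-1}b).$$
There is an isometric $G$-map $W:L^2(S^2)\to L^2(X)$ with $W1=\phi_\lambda$, and it is continuous from $C^\infty$ to $C^\infty$. An element $Y$ of the Lie algebra acts by
\begin{equation}\label{LIE}
V_Y+(1+i\tau)\langle Y_0,b\rangle .
\end{equation}
Here $V_Y$ is a vector field independent of $\tau$, and $Y_0\in\R^3$ is the velocity that $Y$ gives to the base point of $\mathbb H^3$. Let $e=(0,0,1)$ be the fixed point of the $n_z$. Then $H_0=e$ and $H'_0=0$, the fields $V_H,V_{H'}$ vanish at $e$, and the fields $V_{U_1},V_{U_2}$ vanish there to second order. All the $(U_j)_0$ are orthogonal to $e$. We choose the bases so that $\langle(U_j)_0,b\rangle=b_j$ for $j=1,2$.

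Call $\chi\in C^\infty(S^2)$ \emph{$\delta$-admissible} if it is supported in a cap of radius $\delta$ and $|\nabla^j\chi|\le\delta^{-1-j}$ for $j\le2$. Call it a \emph{$\delta$-bump} if it is supported in a cap of radius $O(\delta)$ and $|\nabla^j\chi|\lesssim_j\delta^{-1-j}$ for all $j$. Fix a small absolute $\delta_0$ and put
$$\acal=\sup\{\delta^\kappa\|W\chi\|_p^2:\ 0<\delta\le\delta_0,\ \chi\text{ is $\delta$-admissible}\}.$$
By a partition of unity, $\|W\chi\|_p^2\lesssim\acal\delta^{-\kappa}$ for every $\delta$-bump, and $\|\phi_\lambda\|_p^2\lesssim\acal$. Our goal is to prove $\acal\lesssim\ecal$.

Scales below $\tau^{-1/2}$ give nothing new. In a stereographic coordinate $z$ centered on the cap, dilation by $c^{-1}=(\delta\tau^{1/2})^{-1}\ge1$ has multiplier
$$\big(c(1+|z|^2)/(1+c^2|z|^2)\big)^{1+i\tau}.$$
It therefore takes a $\delta$-bump to a $\tau^{-1/2}$-bump, with no loss of derivatives. Also $\|W\chi\|_p\lesssim\tau\|\chi\|_{H^1}$, by \eqref{LIE} and the embedding $H^1(X)\subset L^3(X)$. These two facts show that $\acal<\infty$.

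For $\Phi\in C^\infty(S^2\times S^2)$ define $\bW\Phi\in C^\infty(X)$ by linearity and continuity from $\bW(\chi_1\otimes\bar\chi_2)=W\chi_1\overline{W\chi_2}$. This is a $G$-map. Call $\Phi$ an \emph{$r$-kernel} if it is supported within $O(r)$ of $(e,e)$ and $|\nabla^j\Phi|\lesssim_jr^{-2-j}$. By Fourier series, an $r$-kernel is a sum of products of $O(r)$-admissible functions, with coefficients of bounded $\ell^1$ norm. Hence
\begin{equation}\label{KER}
\|\bW\Phi\|_q\lesssim\acal r^{-\kappa},\qquad|\bW\Phi|\lesssim\nu .
\end{equation}
Here and below, $\nu$ denotes a countable convex combination of functions $|\psi|^2$, with $\psi$ as in the definition of $\ecal$.

Let $r\ge\tau^{-1/2}$ and put
$$s=(\tau r)^{-1},\qquad\ell=(\tau r^2)^{-1}.$$
On the support of an $r$-kernel, $b_j-b_j'=O(r)$ for $j=1,2$ and $b_3-b_3'=O(r^2)$. So \eqref{LIE} shows that $sU_1,\dots,sU_4$, $\ell H$ and $\ell H'$ take $r$-kernels to $r$-kernels. It also shows that
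\begin{equation}\label{OSC}
sU_j\Phi=ir^{-1}(b_j-b_j')\Phi+\tau^{-1}\cdot(\text{an $r$-kernel}),\qquad j=1,2 .
\end{equation}

\begin{lem}\label{PLANCK}
If $\Phi$ is an $r$-kernel and $\tau^{-1/2}\le r\le2\tau^{-1/2}$, then $|\bW\Phi|\lesssim\tilde P_r\nu$ for some $\nu$. In particular $\|\bW\Phi\|_q\lesssim\ecal r^{-\kappa}$.
\end{lem}

\begin{proof}
In the coordinates $(z/r,w/r,t)$ on $B_r$, the fields $rU_j,H,H'$ form a uniformly smooth frame. Sobolev's inequality bounds $|\bW\Phi(x)|$ by the means over $xB_r$ of the absolute values of finitely many derivatives of $\bW\Phi$ along this frame. Since $s\approx r$ and $\ell\approx1$, each derivative is $\bW$ of an $r$-kernel. Now use the second bound in \eqref{KER}.
\end{proof}

\subsection{Smoothed densities}
Fix a positive radial Schwartz function $\varrho$ on $\R^3$ of integral one, with $\hat\varrho$ supported in the unit ball. Put $Z_r(b,b')=\hat\varrho((b-b')/r)$ and
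$$Q_r\chi=\int_{\R^3}\varrho(y)\big|W(e^{i\langle y,b\rangle/r}\chi)\big|^2dy=\bW\big((\chi\otimes\bar\chi)Z_r\big).$$
Informally, this is $|W\chi|^2$ averaged over $1/r$ wavelengths.

\begin{lem}\label{DENS}
If $\chi$ is a $\delta$-bump and $\tau^{-1/2}\le r\le\delta\le\delta_0$, then
$$\|Q_r\chi\|_q\lesssim\big((r/\delta)^{0.8\gamma}\acal+\ecal\big)\delta^{-\kappa}.$$
\end{lem}

\begin{proof}
The operator $S=\int_K|\chi(ke)|^2R(k)\,dk$ preserves positivity and satisfies the hypotheses of Lemma \ref{VEL}. Let $\omega_r$ be a smooth probability density adapted to the $r$-cap about $e$, so that $\int_K\omega_r(k^{-1}b)\,dk=1$. Let $Z$ be $Z_r$ or $Z_r-Z_{r/2}$. As $Z$ is rotation invariant,
$$\bW\big((\chi\otimes\bar\chi)Z\big)=\int_KR(k)\,\bW\big(\chi(kb)\bar\chi(kb')\,\omega_r(b)Z(b,b')\big)\,dk .$$
Only a set of $k$ of measure $O(\delta^2)$ contributes. Replacing $\chi(kb)\bar\chi(kb')$ by $|\chi(ke)|^2$ changes the kernel by $r\delta^{-3}$ times an $r$-kernel. So by \eqref{KER},
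\begin{equation}\label{FREEZE}
\bW\big((\chi\otimes\bar\chi)Z\big)=S\,\bW(\omega_rZ)+O_{L^q}\big((r/\delta)\acal r^{-\kappa}\big).
\end{equation}

\emph{High frequencies.} The $r$-kernel $\Phi=\omega_r(Z_r-Z_{r/2})$ vanishes on the diagonal. Hence $\Phi=\sum_{j=1}^2ir^{-1}(b_j-b_j')\Phi_j$ with $r$-kernels $\Phi_j$. By \eqref{OSC},
$$\bW\Phi=sU_1\bW\Phi_1+sU_2\bW\Phi_2+\tau^{-1}\bW\Phi_0$$
for another $r$-kernel $\Phi_0$. Since $s/(\ell\delta)=r/\delta\ge\tau^{-1}$, Lemma \ref{VEL}, \eqref{KER} and \eqref{FREEZE} give
$$\|Q_r\chi-Q_{r/2}\chi\|_q\lesssim(r/\delta)^{0.9\gamma}\acal r^{-\kappa}=(r/\delta)^{0.8\gamma}\acal\delta^{-\kappa}.$$
Sum this over $r,r/2,\dots$ until reaching $r_0\in[\tau^{-1/2},2\tau^{-1/2})$. By \eqref{FREEZE} and Lemma \ref{PLANCK}, it remains to show that $\|S\tilde P_{r_0}\nu\|_q\lesssim\ecal\delta^{-\kappa}$.

\emph{Low frequencies.} Let $r_0\le\rho\le\delta$. Call $k(z,w,t)$ adapted if it equals $\rho^{-4}k_0(z/\rho,w/\rho,t)$ with $k_0$ in a bounded set of test functions. Put $R(k)=\int k(g)R(g)\,dg$. Then $|R(k)\nu|\lesssim P_\rho^*\nu$, so $\|R(k)\nu\|_q\lesssim\ecal\rho^{-\kappa}$.

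Differentiating $R(k)\nu$ amounts to applying to $k$ the real vector fields underlying \eqref{FIELDS}. So $\rho U_j$ and $H$ preserve the class of such functions. Moreover the four operators $\rho U_j$ act on $k$ as $\rho$ times four independent constant vector fields in $(z,w)$, up to $\rho^2$ times an adapted kernel. The kernel of $\tilde P_\rho-\tilde P_{2\rho}$ has integral zero in $(z,w)$ for each $t$, so it is a divergence in these variables. Thus
$$(\tilde P_\rho-\tilde P_{2\rho})\nu=\sum_{j=1}^4\rho U_jR(k_j)\nu+\rho^2R(k_5)\nu$$
with adapted $k_j$. Lemma \ref{VEL}, with $s=\rho$ and $\ell=1$, gives
$$\|S(\tilde P_\rho-\tilde P_{2\rho})\nu\|_q\lesssim(\rho/\delta)^{0.8\gamma}\ecal\delta^{-\kappa}.$$
Sum over $\rho=2^jr_0\le\delta$. What is left is $S\tilde P_\rho\nu$ with $\rho\approx\delta$, and its norm is $O(\ecal\delta^{-\kappa})$.
\end{proof}

\subsection{Separated caps}
We use Tao's theorem \cite[Theorem 1.1 and \S9]{T} in the following form. Let $\omega$ be close enough in $C^\infty$ to $-|\xi|^2/2$ on a fixed disc in $\R^2$. If $\hat f_1,\hat f_2$ are supported in subsets of that disc at distance at least $c$, then $v_j=e^{it\omega(-i\nabla)}f_j$ satisfy
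\begin{equation}\label{TAO}
\|v_1v_2\|_{L^{7/4}(\R^3)}\lesssim_c\|f_1\|_2\|f_2\|_2 .
\end{equation}
(The theorem allows any exponent greater than $5/3$.)

\begin{lem}\label{BIL}
Let $\chi_1,\chi_2$ be $\delta$-bumps supported in one cap of radius $2\delta\le2\delta_0$, with supports at distance $\gtrsim\delta$. Let $\Lambda\ge1$. If $\tau\delta^2$ is large enough in terms of $\Lambda$, then
$$\|W\chi_1\,W\chi_2\|_q\lesssim\Lambda^{2\gamma/3}\sum_{j=1}^2\|Q_{\delta/\Lambda}\chi_j\|_q+\Lambda^{-1}\acal\delta^{-\kappa},$$
with a constant independent of $\Lambda$.
\end{lem}

\begin{proof}
Rotate the center of the cap to $e$. Put $\xi=(b_1,b_2)/\delta$ and $\omega(\xi)=(b_3-1)/\delta^2$. This $\omega$ is allowed in \eqref{TAO} if $\delta_0$ is small. For $(y,t)\in\R^2\times\R$ define a function on $X$ by
$$u_j(y,t)=W\big(e^{i(y\cdot\xi+t\omega(\xi))}\chi_j\big).$$
By the definition of $\acal$,
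\begin{equation}\label{GROW}
\|u_j(y,t)\|_p\lesssim(1+|y|+|t|)^2(\acal\delta^{-\kappa})^{1/2}.
\end{equation}

Let $\mathcal B=\{|y|,|t|\le\Lambda\}$. For $(y,t)\in\mathcal B$ consider
$$Y=(\tau\delta)^{-1}(y_1U_1+y_2U_2)+(\tau\delta^2)^{-1}tH .$$
By \eqref{LIE}, in the variable $\xi$ it acts as $it\delta^{-2}+i(y\cdot\xi+t\omega)$ plus a first order operator whose coefficients are $O(\Lambda/\tau\delta^2)$ in $C^\infty$. Solving the transport equation, we find
$$R(e^Y)W\chi_j=e^{it/\delta^2}u_j(y,t)+O_\Lambda(1/\tau\delta^2)\,W(\text{a $\delta$-bump}).$$
The norm of $L^q(X)$ is $G$-invariant. So, up to an allowed error, $\|W\chi_1W\chi_2\|_q$ equals the norm of $u_1u_2$ in $L^q(X\times\mathcal B)$, where $\mathcal B$ is given mass one.

Choose cutoffs $\tilde\chi_j(\xi)$ equal to one near $\operatorname{supp}\chi_j$, with supports still separated. At each point of $X$, and for $|t_0|\le\Lambda\delta$,
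$$u_j(\cdot,t)=e^{i(t-t_0)\omega(-i\nabla)}\tilde\chi_j(-i\nabla)\,u_j(\cdot,t_0).$$
Let $v_j$ be the result of restricting the data $u_j(y',t_0)$ to $|y'|\le C\Lambda$ in this formula. For $(y,t)\in\mathcal B$ and $|y'|>C\Lambda$ the kernel is $O_N(|y'|^{-N})$. So by \eqref{GROW}, replacing $u_1u_2$ by $v_1v_2$ makes an allowed error. Put
$$m(t_0)=\Lambda^{-2}\sum_j\int_{|y|\le C\Lambda}|u_j(y,t_0)|^2dy .$$
At each point of $X$, conservation of mass gives $\|v_1v_2\|_{L^1(\mathcal B)}\lesssim m(t_0)$, and \eqref{TAO} gives $\|v_1v_2\|_{L^{7/4}(\mathcal B)}\lesssim\Lambda^{2/7}m(t_0)$. By H\"older's inequality,
$$\|v_1v_2\|_{L^q(\mathcal B)}\lesssim\Lambda^{2\gamma/3}m(t_0).$$
Average this over $|t_0|\le\Lambda\delta$, and then take the norm in $L^q(X)$. The vector $(y/\delta,t_0/\delta^2)$ runs over a cylinder whose radius and height are $\approx\Lambda/\delta$. Since $\varrho>0$, the average of $m(t_0)$ is $\lesssim\sum_jQ_{\delta/\Lambda}\chi_j$.
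\end{proof}

\subsection{The bound on $\acal$}
We now finish the proof of Proposition \ref{ANAL}. Let $\chi$ be $\delta$-admissible and let $\theta$ be small. Let $\chi'$ be a rotationally symmetric mollification of $\chi$ at scale $\theta\delta$. Then $|\nabla^j(\chi-\chi')|\lesssim\theta^3(\theta\delta)^{-1-j}$ for $j\le2$. Cutting the difference into $O(\theta^{-2})$ pieces gives
\begin{equation}\label{MOLL}
\|W(\chi-\chi')\|_p^2\lesssim\theta^{2-\kappa}\acal\delta^{-\kappa}.
\end{equation}

By a partition of unity, $\chi'=\theta\sum\chi_j$, where the $\chi_j$ are $O(\theta^{-2})$ boundedly overlapping $\theta\delta$-bumps. At a given point of $X$, pick the largest $|W\chi_j|$. Only $O(1)$ supports lie within $\theta\delta$ of that of $\chi_j$, and every other term satisfies $|W\chi_l|^2\le|W\chi_jW\chi_l|$. Hence
$$|W\chi'|^2\lesssim\theta^2\max_j|W\chi_j|^2+\theta^{-2}\max_{j,l}|W\chi_jW\chi_l|,$$
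where the last maximum is over pairs whose supports are at distance at least $\theta\delta$.

Bound the first maximum by an $\ell^q$ sum. Its contribution in $L^q$ is then
$$\lesssim\theta^{2-2/q}\acal(\theta\delta)^{-\kappa}=\theta^{2\gamma-\kappa}\acal\delta^{-\kappa}.$$
To each separated pair apply Lemmas \ref{BIL} and \ref{DENS}, with constants depending on $\theta$. Since $\frac23-0.8=-\frac2{15}$, we obtain
\begin{equation}\label{CLOSE}
\delta^\kappa\|W\chi\|_p^2\le\big(C\theta^{2\gamma-\kappa}+C_\theta\Lambda^{-2\gamma/15}\big)\acal+C_{\theta,\Lambda}\,\ecal,
\end{equation}
provided that $\tau\delta^2\ge C_{\theta,\Lambda}$.

If instead $\tau\delta^2<C_{\theta,\Lambda}$, some $G$-translate of $\chi'$ is a $\tau^{-1/2}$-bump centered at $e$, with constants depending on $\theta$ and $\Lambda$. Lemma \ref{PLANCK} then gives
$$\|W\chi'\|_p^2\lesssim_{\theta,\Lambda}\ecal\tau^{\kappa/2}\lesssim_{\theta,\Lambda}\ecal\delta^{-\kappa}.$$
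With \eqref{MOLL}, this proves \eqref{CLOSE} in this case too.

Choose first $\theta$ and then $\Lambda$ so that the coefficient of $\acal$ in \eqref{CLOSE} is at most $\frac12$. Take the supremum over $\chi$ and $\delta$. Since $\acal$ is finite, $\acal\lesssim\ecal$. This proves Proposition \ref{ANAL}, and with it Theorem \ref{MAIN}.\qed

\subsection{Nodal sets and level sets}

\begin{proof}[Proof of Corollary \ref{NODAL}]
The first assertion is \eqref{DONG} with $f=1$, combined with $c\le\|\phi_\lambda\|_1\le1$. The functions $\phi_\lambda^2$ are bounded in $L^{p/2}$. So if they tend to $1$ as measures, they do so weakly in $L^{p/2}$, and this gives the second assertion.

By \eqref{DONG}, a limit of the weighted nodal measures is a constant multiple of $h\,dV$, where $h$ is a weak $L^2$ limit of $|\phi_\lambda|$. If $h=0$ on $E$, then $\int_E|\phi_\lambda|\to0$. By H\"older's inequality and Theorem \ref{MAIN}, $\int_E\phi_\lambda^2\to0$. Thus $V(E)=0$.
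\end{proof}

\begin{proof}[Proof of Corollary \ref{LEVEL}]
We follow Hezari and Sogge \cite{HeS}. We may assume $\lambda>0$. Apply the Gauss--Green formula on the semianalytic set $\{\phi_\lambda>t\}$ to the $C^1$ fields $\nabla\phi_\lambda$ and $|\nabla\phi_\lambda|\nabla\phi_\lambda$. With $dS$ scaled like $dV$, this gives
$$\int_{\phi_\lambda=t}|\nabla\phi_\lambda|\,dS=\lambda^2\int_{\phi_\lambda>t}\phi_\lambda\,dV\ge\lambda^2\big(\tfrac12\|\phi_\lambda\|_1-|t|\big),$$
$$\int_{\phi_\lambda=t}|\nabla\phi_\lambda|^2\,dS\lesssim\|\nabla\phi_\lambda\|_2\|\nabla^2\phi_\lambda\|_2\lesssim\lambda^3 .$$
For small $|t|$ the first integral is $\gtrsim\lambda^2$, by Theorem \ref{MAIN}. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Examples}

\noindent{\bf (i) Theta lifts.} Theorem \ref{MAIN} cannot hold for all $p$. On certain congruence hyperbolic $3$-manifolds there are sequences of Hecke--Maass forms with $\|\phi_\lambda\|_\infty\ge\lambda^{1/2-o(1)}$; see Rudnick--Sarnak \cite{RS} and Mili\'cevi\'c \cite{Mi}. Since $\|\phi_\lambda\|_\infty\lesssim\lambda^{3/p}\|\phi_\lambda\|_p$, their $L^p$ norms are unbounded for every $p>6$. So high peaks do occur. By Theorem \ref{MAIN}, the peaks above height $t$ carry mass $O(t^{2-p})$, uniformly in $\lambda$.

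\medskip
\noindent{\bf (ii) Gaussian beams.} On the round $3$-sphere the highest weight harmonics have $L^1$ norm $\approx\lambda^{-1/2}$. Their mass in phase space lies in a bounded number of tubes of radius $\lambda^{-1/2}$. For a density carried by one such tube, the norm in Proposition \ref{ARITH} has size $r^{-4/q'}$ when $r\ge\lambda^{-1/2}$. That proposition lowers the exponent $4$ to any $\epsilon>0$, and Proposition \ref{ANAL} needs only $\frac1{10}$.

\section{Possible improvements}\label{IMPROVE}

Our exponent $p$ is very close to $2$, because $\eta$ shrinks at each step of the induction on $\alpha$. We have not tried to compute it.

The question of \cite{SZ} remains open without Hecke symmetry. On an arbitrary compact hyperbolic $3$-manifold, Proposition \ref{ANAL} reduces it to a non-concentration estimate in phase space, which we cannot prove in that generality.

In dimension $n\ge4$ both halves of the argument need a new idea. The bilinear theorem then loses at least $\Lambda^{(n-2)\gamma/2}$, which velocity averaging no longer recovers. Also, non-tempered automorphic representations are too numerous for an analogue of Lemma \ref{EXC} to be expected.

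\end{document}
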